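\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\title[Additivity violation of the entanglement of purification]
{Khintchine's inequality and unbounded additivity violation of the entanglement of purification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\langle#1|}

\begin{document}

\begin{abstract}
We construct separable states on $\C^d\otimes\C^d$ whose entanglement of purification exceeds its regularization by $c(\log d)^{1/8}$. Consequently, two-copy additivity violations can be arbitrarily large, and no fixed number of copies determines the regularized quantity up to an additive constant. The proof combines the matrix Khintchine inequality with a count of four-cycles.
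\end{abstract}

\maketitle

\section{Introduction}

The \emph{entanglement of purification} $E_P(\rho)$ of a bipartite state is the least entanglement of any of its purifications. Terhal, Horodecki, Leung and DiVincenzo \cite{THLD} proved that
$$E_P^\infty(\rho)=\lim_n \tfrac1n E_P(\rho^{\otimes n})$$
is the number of ebits per copy needed to prepare $\rho$ with vanishing communication. They asked whether $E_P=E_P^\infty$. The question also matters in holography, where $E_P$ has a conjectured geometric dual \cite{UT}. Definitions are given in section \ref{sec:notation}.

The corresponding question for the Minimum Output Entropy (MOE) was answered negatively by Hastings \cite{Has}. Collins \cite{Col} showed that one norm inequality, Haagerup's, accounts for the violation. That approach was developed in \cite{CY}, and unbounded violations in finite dimension are now known \cite{Wan,CLW}.

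Although $E_P$ is also a minimal output entropy, it is not covered by Shor's equivalences \cite{Sho}. The Bell state argument used for the MOE does not apply either, because it correlates the two copies, whereas a purification of $\rho\otimes\rho$ must leave them independent. The closest earlier work is that of Chen and Winter \cite{CW}. They proved an upper bound on $E_P^\infty$ and found numerically that it lies slightly below $E_P$ for some two-qubit Werner states. We believe that a computer-assisted certificate for this example has been announced, although we cannot supply a reference, and we claim no priority for the bare failure of additivity. A two-qubit violation is necessarily smaller than one bit. It leaves open whether $E_P$ always gives the operational cost up to a universal constant. We show that it does not.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every large enough $d$, some separable state $\rho$ on $\C^d\otimes\C^d$ satisfies
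$$E_P(\rho)-E_P^\infty(\rho)\geq c(\log d)^{1/8}.$$
Moreover, with suprema over finite dimensional separable states $\sigma$,
\begin{enumerate}
\item[(a)] $\sup_\sigma\big(2E_P(\sigma)-E_P(\sigma\otimes\sigma)\big)=\infty$;
\item[(b)] $\sup_\sigma\big(\frac1nE_P(\sigma^{\otimes n})-E_P^\infty(\sigma)\big)=\infty$ for every $n\geq1$.
\end{enumerate}
\end{theorem}

In our example each party holds partial information about a shared random key. On average, many bits of the key are hidden from the two parties together, and over many copies these bits cost nothing. With constant probability, however, no bit is hidden. We arrange that this event is too complicated for any economical purification to detect, so that a single copy has to pay for almost the whole key.

As in \cite{Col}, the single-copy bound rests on a norm inequality that holds for all choices of coefficients. We use the matrix Khintchine inequality, whose free counterpart is Haagerup's inequality for words of length one with operator coefficients \cite{HP}.

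Several ingredients are borrowed. The many-copy bound is that of \cite{CW}, a quantum version of Wyner's argument \cite{Wyn}. Revealing a secret only when a two-party predicate holds is the idea of conditional disclosure \cite{GIKM}. The map $\pi$ below comes from Gabidulin codes \cite{Gab}. Our tags are modelled on the states used in \cite{AGHY} to obstruct quantum Huffman coding.

\emph{Organization of the paper}: Section \ref{sec:preliminary} fixes notation and states the results that we quote. Section \ref{sec:main} contains the construction, the main estimate and the proof of Theorem \ref{thm:main}.

\section{Preliminary material}\label{sec:preliminary}

\subsection{Notations of Quantum Information Theory}\label{sec:notation}

Hilbert spaces are finite dimensional and logarithms are in base $2$. We write $H(\rho)=-\Tr\rho\log\rho$. The Schatten norms are $\|\cdot\|_p$ and the operator norm is $\|\cdot\|$. For a state $\rho$ on $A\otimes B$,
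$$E_P(\rho)=\min_\psi H(\Tr_{BB'}\proj\psi),$$
where $\psi\in AA'\otimes BB'$ runs over the purifications of $\rho$. We call $AA'$ Alice's space and $BB'$ Bob's space. We view $\psi$ as a matrix from Bob's space to Alice's, so that the entropy above is $H(\psi\psi^*)$. Since $E_P$ is subadditive, $E_P(\rho^{\otimes n})\geq nE_P^\infty(\rho)$.

If the states $\sigma_i$ have mutually orthogonal marginals on $A$ and also on $B$, then
\begin{equation}\label{eq:flag}
E_P\Big(\sum_ip_i\sigma_i\Big)=H(p)+\sum_ip_iE_P(\sigma_i).
\end{equation}
Indeed, every purification is a block diagonal matrix $\bigoplus_i\sqrt{p_i}\,\psi_i$ in which $\psi_i$ purifies $\sigma_i$. Conversely, any choice of the $\psi_i$ yields a purification once $i$ is copied into $A'$.

\subsection{The covering bound}

\begin{proposition}[\cite{CW}]\label{prop:covering}
Let $\rho=\E_w\,\alpha_w\otimes\beta_w$ be a finite mixture of product states. Then
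$$E_P^\infty(\rho)\leq I(W:AB)=H(\rho)-\E_wH(\alpha_w\otimes\beta_w).$$
\end{proposition}

\begin{proof}
Let $R>I(W:AB)$. By the covering lemma of Ahlswede and Winter \cite{AW}, $\rho^{\otimes n}$ is within trace distance $o(1)$ of a uniform mixture of at most $2^{nR}$ states $\bigotimes_{i\leq n}\alpha_{w_i}\otimes\beta_{w_i}$. This mixture has a purification of Schmidt rank at most $2^{nR}$. By the asymptotic continuity of $E_P$ \cite{THLD}, the approximation changes $E_P$ by $o(n)$.
\end{proof}

\subsection{Khintchine's inequality}

\begin{theorem}[\cite{LP,Buc}]
If $Y_w$ are Hermitian matrices, $\varepsilon_w$ are independent uniform signs and $s$ is even, then
$$\E\Tr\Big(\sum_w\varepsilon_wY_w\Big)^s\leq s^{s/2}\Tr\Big(\sum_wY_w^2\Big)^{s/2}.$$
\end{theorem}

By symmetrization, independent centred variables $\eta_w\in[-1,1]$ satisfy
\begin{equation}\label{eq:khintchine}
\E\Tr\Big(\sum_w\eta_wY_w\Big)^s\leq(2\sqrt s)^s\Tr\Big(\sum_wY_w^2\Big)^{s/2}.
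\end{equation}
The left side involves only moments of order $s$, so $s$-wise independence suffices.

\section{Main result}\label{sec:main}

\subsection{The model}

Throughout, $m$ is a sufficiently large even integer. Let $t=2^{-j}$ be the largest power of two with $t\leq10^{-10}/m$, and put
$$k=16(6m+1)/t,\qquad K=2^{2k},\qquad r=100k,\qquad s=100m.$$
Thus $k$ and $r$ are of order $m^2$. The \emph{key} $w$ is uniform in $\W=(\F_{2^r}^4)^m$, a set of size $M=2^{4rm}$.

\smallskip\emph{A code.} For a subspace $\mathcal C\subset\F_2^m$ and $J\subset[m]$, let $\Delta(J)$ be the dimension of the space of words of $\mathcal C$ supported in $J$. We fix $\mathcal C$ of dimension at least $m/2$ such that, for a uniform subset $J$,
\begin{equation}\label{eq:code}
p:=\Prob(\Delta(J)=0)\geq1/3.
\end{equation}
To see that this is possible, take the kernel of a random $\frac m2\times m$ matrix. Each $J$ with $|J|\leq m/2-2$ then has $\Delta(J)=0$ with probability at least $3/4$, and these sets make up a fraction $1/2-o(1)$ of all subsets. Note also that $\Delta(J)\geq|J|-m/2$ for every $J$.

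\smallskip\emph{Cells.} Identify $\F_{2^r}$ with $\F_2^r$, with its usual dot product, and write $u(1)$ for the first coordinate of $u$. Define an $\F_2$-linear map
$$\pi:\F_2^r\otimes\F_2^r\to\F_{2^r}^4,\qquad \pi(a\otimes v)=(av,a^2v,a^4v,a^8v).$$
Its kernel contains no nonzero tensor of rank at most $4$. This is because the Moore matrix $(a_i^{2^{l-1}})_{i,l\leq n}$ of $\F_2$-independent elements $a_1,\dots,a_n$ is invertible.

Let $Q=\{u\in\F_2^r:u(1)=1\}$, $q=|Q|=2^{r-1}$ and $N=q^m$. For $a,v\in Q^m$ define subspaces of $\W$ by
\begin{align*}
D_a&=\big\{(\pi(a_i\otimes u_i))_{i\leq m}:\ a_i\cdot u_i=0\text{ for all }i,\ \ (u_i(1))_{i\leq m}\in\mathcal C\big\},\\
D'_v&=\big\{(\pi(u_i\otimes v_i))_{i\leq m}:\ u_i\in\F_2^r\big\}.
\end{align*}
Alice's \emph{cell} is $x=(a,w+D_a)$ and Bob's is $y=(v,w+D'_v)$, where $a$ and $v$ are uniform. We also regard a cell as a set of keys, of size at most $2^{rm}$.

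The equation $a_i\otimes u_i=u_i'\otimes v_i$ forces $u_i\in\{0,v_i\}$. Hence
\begin{equation}\label{eq:atom}
\dim(D_a\cap D'_v)=\Delta(J(a,v)),\qquad J(a,v)=\{i:a_i\cdot v_i=0\}.
\end{equation}
Since $\Prob(a_i\cdot v_i=0)=1/2-2^{-r}$, the law of $J(a,v)$ is within total variation $m2^{-r}$ of uniform.

\smallskip\emph{Signatures.} Identify the set $\W$ with $\F_M$. Let $h:\W\to\{0,1\}^j$ be a uniform polynomial of degree less than $s$, followed by the projection onto $j$ bits. The values of $h$ are uniform and $s$-wise independent. Let $\mu$ be the uniform measure on the set $\Omega$ of pairs $(h,z)$ with $z\in\{0,1\}^j$. The functions
$$P_w(h,z)=1_{h(w)=z}$$
are $s$-wise independent under $\mu$, with mean $t$. A \emph{signature} of $w$ is a pair $(h,h(w))$ with $h$ uniform. Its law is $\mu_w=t^{-1}P_w\,\mu$.

\smallskip\emph{Tags.} In a space with orthonormal basis $\{\ket\emptyset\}\cup\{\ket w\}_{w\in\W}$, the \emph{tag} of $w$ is
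$$\theta_w=\tfrac{\sqrt3}2\ket\emptyset+\tfrac12\ket w .$$

\smallskip\emph{The state.} Given $w$, each party receives a cell, a signature and a tag, and all random choices are independent. Viewing probability measures as diagonal states,
$$\alpha_w=\E_a\proj{a,w+D_a}\otimes\mu_w\otimes\proj{\theta_w},$$
and $\beta_w$ is defined in the same way from $D'_v$. Our state is
$$\rho_m=\E_w\,\alpha_w\otimes\beta_w .$$
It is separable, and its local dimensions are at most $M^{s+5}=2^{O(m^4)}$.

\subsection{Two lemmas}

The first lemma counts four-cycles of cells. For $a\in Q^m$ and $e\in D_a$, put
$$\nu_a(e)=\E_{a',v,v'}\,\#\big\{(e_2,e_3,e_4)\in D'_v\times D_{a'}\times D'_{v'}:\ e+e_2+e_3+e_4=0\big\}.$$

\begin{lemma}\label{lem:cycles}
We have $\sum_e\nu_a(e)\leq2^{6m}$, and $\nu_a(e)\leq2^{6m-r}$ for $e\neq0$. The same holds with the two parties exchanged.
\end{lemma}

\begin{proof}
Dropping the constraints in the definition of $D_a$ only increases the counts. It makes them symmetric in the two parties and multiplicative over the $m$ coordinates. So consider one coordinate. The sum $e+e_2+e_3+e_4$ comes from a tensor of rank at most $4$, so we may count in $\F_2^r\otimes\F_2^r$.

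Let $\alpha=\dim\operatorname{span}(a,a')$ and $\beta=\dim\operatorname{span}(v,v')$. The four subspaces span a space of dimension $r(\alpha+\beta)-\alpha\beta$, so $2^{r(4-\alpha-\beta)+\alpha\beta}$ quadruples have sum zero. The mean of this number is at most
$$16+2\cdot2^{r+2}/q+2^{2r+1}/q^2=40.$$

Now fix $e=a\otimes u\neq0$. Reducing the second tensor factor modulo $\operatorname{span}(v,v')$ shows that a solution exists only if $a'=a$ or $u\in\operatorname{span}(v,v')$. There are then at most $4$ solutions if $v\neq v'$, and at most $2^{r+1}=4q$ if $v=v'$. The case $a'=a$ contributes at most $8/q$ to the mean. The case $u\in\operatorname{span}(v,v')$ contributes at most $12/q+4/q$. The total is at most $48\cdot2^{-r}$. Taking products over the coordinates gives both claims.
\end{proof}

The second lemma says that a subspace of small dimension cannot accommodate many signed states. Functions on $\Omega$ act as diagonal operators on $\C^\Omega$.

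\begin{lemma}\label{lem:signature}
Let $X\subset\W$ with $|X|\leq2^{rm}$, and let $\mathcal H$ be any Hilbert space. For $w\in X$, let $\sigma_w$ be a state on $\C^\Omega\otimes\mathcal H$ whose first marginal is $\mu_w$. If $\Pi$ is a projection of rank $R\leq2^{-20k}|X|$, then
$$\E_{w\in X}\Tr\Pi\sigma_w\leq8t.$$
\end{lemma}

\begin{proof}
We may assume $R\geq1$. For $\omega\in\Omega$ put $\Pi_\omega=\Pi1_\omega\Pi$, and let
$$\Omega_0=\{\omega:\Tr\Pi_\omega\leq R/(t^2|\Omega|)\}.$$
By Markov's inequality $\mu(\Omega_0^c)\leq t^2$, so $\mu_w(\Omega_0^c)\leq t$. Let $u_w$ be a unit vector in the range of $\Pi$ maximizing $c_w=\langle u_w,1_{\Omega_0}P_wu_w\rangle$. Since $P_w\sigma_w^{1/2}=\sigma_w^{1/2}$, we have
$$\|\Pi\sigma_w^{1/2}\|_2\leq\sqrt{c_w}+\sqrt t.$$
It is therefore enough to prove $\E_wc_w\leq3t$.

Let $T=\sum_wu_wu_w^*$ and $Y_w=T^{-1/2}u_wu_w^*T^{-1/2}$, with inverses taken on the support of $T$. Then $\sum Y_w\leq1$ and $\sum\|Y_w\|\leq R$. So the set $G=\{w:\|Y_w\|\leq2^{-10k}\}$ contains all but a fraction $2^{-10k}$ of $X$, and $\sum_GY_w^2\leq2^{-10k}\Pi$. By \eqref{eq:khintchine} and Markov's inequality, the set
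$$\Omega_1=\Big\{\omega:\Big\|\sum_{w\in G}(P_w(\omega)-t)Y_w\Big\|>t\Big\}$$
has measure at most $R\,(2\sqrt s\,2^{-5k}/t)^s\leq R\,2^{-4ks}=R\,2^{-4rm}$. Now
$$\sum_{w\in G}c_w=\sum_{\omega\in\Omega_0}\Tr\Big[T^{1/2}\Pi_\omega T^{1/2}\sum_{w\in G}P_w(\omega)Y_w\Big].$$
The inner sum has norm at most $1$, and at most $2t$ outside $\Omega_1$. The weights $\Tr T\Pi_\omega$ add up to $|X|$ over $\Omega$, and on $\Omega_0$ each is at most $|X|R/(t^2|\Omega|)$. Hence
$$\E_wc_w\leq2^{-10k}+2t+t^{-2}R^22^{-4rm}\leq3t.$$
\end{proof}

\subsection{Main Estimate}

Sharing the whole key gives $E_P(\rho_m)\leq\log M$. One cannot do much better.

\begin{theorem}\label{thm:estimate}
For $m$ large enough, $E_P(\rho_m)\geq\log M-\sqrt m/100$.
\end{theorem}

\begin{proof}
Let $\psi$ be a purification of $\rho_m$. We may assume $H(\psi\psi^*)\leq\log M$. Draw an eigenvalue $\lambda_i$ of $\psi\psi^*$ with probability $\lambda_i$, and set $L=-\log(M\lambda_i)$. Then
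$$H(\psi\psi^*)=\log M+\E L,$$
so it suffices to show that $\E L_-\leq\sqrt m/100$.

We write $1_x$ and $1_y$ for the projections onto given values of the two cell registers. For a matrix $\zeta$, we write $\zeta_{xy}=1_x\zeta1_y$. For a function $g(a,v)$, we write $g\zeta$ for the matrix with blocks $g(a,v)\zeta_{xy}$.

\smallskip\emph{Step 1: a rough bound.}
We have $\|\psi_{xy}\|_2^2=|x\cap y|/(MN^2)$. As $|x\cap y|$ is an integer, $\|\psi_{xy}\|_2\leq|x\cap y|/(N\sqrt M)$. Expand
\begin{equation}\label{eq:four}
\|\psi\|_4^4=\sum_{x,y,x',y'}\Tr\big(\psi_{xy}\psi_{x'y}^*\psi_{x'y'}\psi_{xy'}^*\big).
\end{equation}
This is at most $M^{-2}N^{-4}$ times the number of \emph{configurations}, by which we mean choices of four cells and four keys with
$$w_1\in x\cap y,\quad w_2\in x'\cap y,\quad w_3\in x'\cap y',\quad w_4\in x\cap y'.$$
A configuration is determined by $a,a',v,v'$, one key, and the four successive differences of keys, which sum to zero. Lemma \ref{lem:cycles} therefore gives
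\begin{equation}\label{eq:rough}
\E\,2^{-L}=M\|\psi\|_4^4\leq2^{6m}.
\end{equation}
By $\E L\leq0$ and Jensen's inequality, $\E L_+\leq\E L_-\leq6m+1$. Thus $\Prob(L>k)\leq t/16$, and we can write
\begin{equation}\label{eq:split}
\psi=\psi_0+\psi_1,\qquad\operatorname{rank}\psi_0\leq2^kM,\qquad\|\psi_1\|_2^2\leq t/16.
\end{equation}

\smallskip\emph{Step 2: decomposition along the keys.}
The joint state of the tags is supported on the span of the vectors $\theta_w\otimes\theta_w$. Hence
$$\psi=M^{-1/2}\sum_w\Phi_w,\qquad\Phi_w=\theta_w\otimes\theta_w\otimes\varphi_w$$
for some vectors $\varphi_w$. Projecting both tags onto $\ket w$ shows that $\varphi_w$ purifies the classical part of $\alpha_w\otimes\beta_w$. So $\Phi_w$ purifies $\alpha_w\otimes\beta_w$.

Projecting both tags onto $\ket\emptyset^\perp$ sends $\psi$ to the block diagonal matrix $\frac1{4\sqrt M}\bigoplus_w\varphi_w$. This operation increases neither rank nor norm. List together the squared singular values of all the $\Phi_w$. By \eqref{eq:split}, those beyond the largest $2^kM$ add up to at most $tM$.

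Let $\Phi_w'=U_wS_wV_w^*$ be the part of the singular value decomposition of $\Phi_w$ whose squared singular values are at least $1/K$. Its rank is at most $K$, and
\begin{equation}\label{eq:trunc}
\E_w\|\Phi_w-\Phi'_w\|_2^2\leq t+2^k/K\leq2t.
\end{equation}
Since $U_wU_w^*\leq K\Phi_w\Phi_w^*$, we have $1_xU_w=0$ unless $w\in x$, and $\|1_xU_w\|_2^2\leq K/N$. The same holds for $V_w$.

\smallskip\emph{Step 3: a local filter.}
For each cell $x$ of Alice, the operator $N\sum_{w\in x}1_xU_wU_w^*1_x$ has trace at most $K|x|$. Let $\Pi_x$ be its spectral projection for the eigenvalues above $2^{25k}$. The rank of $\Pi_x$ is at most $2^{-23k}|x|$. Let $\Pi_A=\bigoplus_x\Pi_x$, and define $\Pi_y$ and $\Pi_B$ likewise for Bob. Put
$$\xi_w=(1-\Pi_A)\Phi_w'(1-\Pi_B),\qquad\zeta=M^{-1/2}\sum_w\xi_w.$$
In each cell, apply Lemma \ref{lem:signature} to the states $N1_x\Phi_w\Phi_w^*1_x$, $w\in x$. Averaging over cells gives $\E_w\|\Pi_A\Phi_w\|_2^2\leq8t$, and the same holds for Bob. Together with \eqref{eq:trunc}, this yields
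\begin{equation}\label{eq:close}
\big(\E_w\|\Phi_w-\xi_w\|_2^2\big)^{1/2}\leq2\sqrt{8t}+\sqrt{2t}\leq8\sqrt t.
\end{equation}
This does not yet imply that $\zeta$ is close to $\psi$, since the errors of different keys could interfere constructively.

The blocks of $\xi_w$ vanish unless $w\in x\cap y$, and then
$$(\xi_w)_{xy}=N^{-1}A_{w,x}S_wB_{w,y}^*,$$
where $A_{w,x}=\sqrt N(1-\Pi_x)1_xU_w$ and $B_{w,y}=\sqrt N(1-\Pi_y)1_yV_w$. We have $\|A_{w,x}\|_2^2\leq K$, and the choice of $\Pi_x$ gives
$$\sum_{w'\in x}\|A_{w',x}^*A_{w,x}\|_2^2\leq2^{25k}K.$$
By Lemma \ref{lem:cycles}, $\sum_{e\neq0}\nu_a(e)^2\leq2^{12m-r}$. Since $6m\leq k$, the Cauchy--Schwarz inequality shows that, for $x=(a,w+D_a)$,
\begin{equation}\label{eq:overlap}
\sum_{e\in D_a\setminus\{0\}}\nu_a(e)\,\|A_{w+e,x}^*A_{w,x}\|_2\leq2^{6m-r/2}\sqrt{2^{25k}K}\leq2^{-35k}.
\end{equation}
The same estimates hold for Bob.

\smallskip\emph{Step 4: norms of the filtered vector.}
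We claim that
\begin{equation}\label{eq:two}
\|\zeta\|_2^2\leq1+2^{-33k},
\end{equation}
and that every function $g(a,v)$ with $|g|\leq1$ satisfies
\begin{equation}\label{eq:fourg}
M\|g\zeta\|_4^4\leq\E_w\|g\xi_w\|_4^4+4\cdot2^{-29k}.
\end{equation}

In $\|\zeta\|_2^2$, the terms with equal keys give $\E_w\|\xi_w\|_2^2\leq1$. Distinct keys $w$ and $w+e$ in $x\cap y$ contribute at most $M^{-1}N^{-2}K\|A_{w+e,x}^*A_{w,x}\|_2$. The solution $(e_2,e_3,e_4)=(e,0,0)$ shows that $\Prob_v(e\in D_v')\leq\nu_a(e)$. So \eqref{eq:overlap} gives \eqref{eq:two}.

For \eqref{eq:fourg}, expand $\|g\zeta\|_4^4$ as in \eqref{eq:four} into a sum over configurations. Those with $w_1=w_2=w_3=w_4$ give $M^{-1}\E_w\|g\xi_w\|_4^4$. Any configuration contributes at most
$$\frac{\|A_{w_4,x}^*A_{w_1,x}\|_2\,\|B_{w_1,y}^*B_{w_2,y}\|_2\,\|A_{w_2,x'}^*A_{w_3,x'}\|_2\,\|B_{w_3,y'}^*B_{w_4,y'}\|_2}{M^2N^4}$$
in absolute value. If the keys are not all equal, one of the four factors involves two distinct keys. Bound the other three by $K$ and sum the remaining one with \eqref{eq:overlap}. Each of the four positions contributes at most $M^{-1}K^32^{-35k}$, which proves \eqref{eq:fourg}. Taking $g=1$, we obtain
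\begin{equation}\label{eq:flat}
\|\zeta\|_4^4\leq2/M.
\end{equation}

\smallskip\emph{Step 5: $\psi$ is close to $\zeta$.}
Let $f(a,v)$ be the indicator of $D_a\cap D_v'=0$, and let $g=f-p$ with $p$ as in \eqref{eq:code}. A block on which $f=1$ involves at most one key. So the matrices $f(\Phi_w-\xi_w)$ are orthogonal, and \eqref{eq:close} gives $\|f(\psi-\zeta)\|_2\leq8\sqrt t$. Since $\|f\psi\|_2^2\geq p-m2^{-r}$, it follows that
\begin{equation}\label{eq:f}
\operatorname{Re}\langle\psi,f\zeta\rangle\geq p-9\sqrt t.
\end{equation}

By \eqref{eq:atom}, $f$ is a function of the $m$ signs $(-1)^{a_i\cdot v_i}$. Its Fourier expansion reads
$$g=\sum_{\emptyset\neq I\subset[m]}\hat f(I)\prod_{i\in I}(-1)^{a_i\cdot v_i},\qquad|\hat f(I)|\leq1.$$
The $q\times q$ matrix $((-1)^{u\cdot u'})_{u,u'\in Q}$ is a Hadamard matrix, of norm $\sqrt q$. Therefore $g$, as an $N\times N$ matrix, has norm $\|g\|\leq2^mN/\sqrt q$.

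Each $\xi_w$ is a sum of at most $K$ matrices $uu'^*$ in which all blocks of the vectors $u$ and $u'$ have norm at most $\sqrt{K/N}$. For fixed $w$ these blocks are indexed by $a$ and $v$. Up to isometries, $g(uu'^*)$ is the matrix $g$ multiplied on each side by the diagonal matrix of block norms. Consequently
$$\|g\xi_w\|\leq K^2\|g\|/N\leq2^{-45k}.$$
As $\|g\xi_w\|_2\leq1$, inequality \eqref{eq:fourg} gives $\|g\zeta\|_4^4\leq2^{-25k}/M$. By \eqref{eq:split}, $\|\psi_0\|_{4/3}\leq(2^kM)^{1/4}$. H\"older's inequality now yields
\begin{equation}\label{eq:g}
|\langle\psi,g\zeta\rangle|\leq\|\psi_0\|_{4/3}\|g\zeta\|_4+\|\psi_1\|_2\|\zeta\|_2\leq2^{-6k}+\sqrt t/2\leq\sqrt t.
\end{equation}
Since $p\zeta=f\zeta-g\zeta$ and $p\geq1/3$, inequalities \eqref{eq:f} and \eqref{eq:g} give $\operatorname{Re}\langle\psi,\zeta\rangle\geq1-30\sqrt t$. With \eqref{eq:two}, we get
$$\|\psi-\zeta\|_2^2\leq61\sqrt t.$$

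\smallskip\emph{Step 6: the entropy.}
For $\ell\geq0$, let $E_\ell$ be the spectral projection of $\psi\psi^*$ for the eigenvalues above $2^\ell/M$. Its rank is at most $2^{-\ell}M$, so \eqref{eq:flat} gives $\|E_\ell\zeta\|_2^2\leq2^{(1-\ell)/2}$. Therefore
$$\Prob(L<-\ell)=\|E_\ell\psi\|_2^2\leq122\sqrt t+2^{(3-\ell)/2}.$$
We use this bound for $\ell\leq6m$. For larger $\ell$ we use $\Prob(L<-\ell)\leq2^{6m-\ell}$, which follows from \eqref{eq:rough}. Integrating over $\ell$,
$$\E L_-\leq732\,m\sqrt t+10\leq0.00732\sqrt m+10.$$
This is at most $\sqrt m/100$ for large $m$.
\end{proof}

\subsection{Application to violation}

\begin{proposition}\label{prop:upper}
For $m$ large enough, $E_P^\infty(\rho_m)\leq\log M-0.09\sqrt m$.
\end{proposition}

\begin{proof}
We bound $I(W:AB)$ by the chain rule. Write $\Delta=\Delta(J(a,v))$. Given the two cells, the key is uniform on a set of size $2^\Delta$. So the cells carry $\log M-\E\Delta$ bits of information. The two hash functions are independent of the key and the cells, so the signatures add at most $2j$ bits. Given the cells, each tag has weight $3/4$ on $\ket\emptyset$ and weight $1/4$ on $2^\Delta$ other basis vectors. Its entropy is thus at most $1+\Delta/4$. Altogether,
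$$I(W:AB)\leq\log M-\tfrac12\E\Delta+2j+2.$$
By the central limit theorem,
$$\E\Delta\geq\E\big(|J(a,v)|-m/2\big)_+=(1+o(1))\sqrt{m/(8\pi)},$$
and this exceeds $0.19\sqrt m$ for large $m$. Since $j=O(\log m)$, Proposition \ref{prop:covering} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:estimate} and Proposition \ref{prop:upper},
$$\Gamma_m:=E_P(\rho_m)-E_P^\infty(\rho_m)\geq0.08\sqrt m.$$
The local dimensions are $2^{O(m^4)}$. So $\rho_m$ embeds in $\C^d\otimes\C^d$ for some $m$ of order $(\log d)^{1/4}$, which proves the first claim.

For (a), let $e_n=E_P(\rho_m^{\otimes n})$. Telescoping gives
$$\Gamma_m=\sum_{i\geq0}2^{-i-1}\big(2e_{2^i}-e_{2^{i+1}}\big).$$
The weights add up to one. Hence some $\sigma=\rho_m^{\otimes2^i}$ satisfies $2E_P(\sigma)-E_P(\sigma\otimes\sigma)\geq\Gamma_m$.

For (b), add a new basis vector $\ket\bot$ to each side and let
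$$\sigma=\tfrac1n\rho_m+\big(1-\tfrac1n\big)\proj{\bot\bot}.$$
By \eqref{eq:flag}, $E_P(\sigma^{\otimes l})=l\,H(\frac1n,1-\frac1n)+\E\,e_{b_l}$, where $b_l$ is binomial with parameters $l$ and $1/n$, and $e_0=0$. Letting $l\to\infty$ gives $E_P^\infty(\sigma)=H(\frac1n,1-\frac1n)+E_P^\infty(\rho_m)/n$. Therefore
$$E_P(\sigma^{\otimes n})-nE_P^\infty(\sigma)=\E\big[e_{b_n}-b_nE_P^\infty(\rho_m)\big]\geq\Prob(b_n=1)\,\Gamma_m\geq\Gamma_m/3.$$
This tends to infinity with $m$.
\end{proof}

We end with the limits of the result. We have no reason to think that the exponent $1/8$ is optimal. The gap is also small compared with $E_P(\rho_m)$ itself, which is of order $m^3$. We do not know whether $E_P-E_P^\infty$ can be proportional to $\log d$, or whether $E_P/E_P^\infty$ can be unbounded. In particular, our example does not decide whether the two quantities agree to leading order, which is the form of the question that arises in \cite{UT}.

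\end{document}
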